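\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\git}{/\!\!/}
\def\k{{\Bbbk}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newtheorem*{notation}{Notation}

\begin{document}
\title{The topology of reductive quotients and base change}
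\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a reductive group $G$ act on a smooth scheme $X$ over a discrete
valuation ring of residue characteristic $p\ge0$. We prove that the
quotient $X\git G$ has no vanishing cycles, and that its intersection
complex specialises to the intersection complex. Hence projective GIT
quotients of smooth families have the same cohomology, intersection
cohomology and fundamental group, away from $p$, in all
characteristics. No restriction is placed on $p$ or on the stabilisers.
We also obtain a cohomological form of Luna's slice theorem in every
characteristic, and show that the number of closed orbits of an
admissible module over $\F_q$ is a polynomial in $q$ independent of $p$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\begin{notation}
Throughout, $\k$ is an algebraically closed field of characteristic
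$p\ge0$, and $R$ is a complete discrete valuation ring, of equal or mixed
characteristic, with residue field $\k$ and fraction field $K$. We write
$\bar R$ for the integral closure of $R$ in an algebraic closure $\bar K$.
The prime $\ell$ is invertible wherever we take cohomology, all
cohomology is \'etale, and $\E=\overline{\Q}_\ell$. The intersection
complex $\IC$ has coefficients in $\E$ and is generically the constant
sheaf in degree $0$. If $C$ is locally closed, then $\cF_C$ is the
restriction of $\cF$ to $C$, extended by zero.

A group scheme $G$ over a noetherian base is {\em reductive} if it is
smooth and affine, $G^\circ$ has reductive fibres and $G/G^\circ$ is
finite. A {\em reductive quotient} is a $G$-invariant affine morphism
$\pi\colon X\to Y$ of separated schemes of finite type, with $G$
reductive and $\mathcal O_Y=(\pi_*\mathcal O_X)^G$. We write
$Y=X\git G$. This covers the quotients of affine schemes and of the
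semistable loci of projective schemes. For a $G$-module $V$ we shorten
$\PP(V)^{ss}\git G$ to $\PP(V)\git G$.
\end{notation}

\subsection{}\label{setup}
We first recall how the nullcone behaves under a change of
characteristic. Let $\mathfrak G$ be a split connected reductive group
over $\Z$, let $V'$ be a finite-dimensional module for
$G'=\mathfrak G_\C$, and let $V_\Z\subset V'$ be an admissible (that is,
$\mathfrak G$-stable) lattice. By a theorem of Seshadri \cite{Ses},
semistability in $V_\Z$ is defined over $\Z$. Clarke and Premet \cite{CP}
combined this with the Kirwan--Ness theorem. They showed that the
Hesselink strata of the nullcone of $V_\Z\otimes\k$ have the same labels
and dimensions for all $\k$, and that the number of $\F_q$-points of the
nullcone is a polynomial in $q$ independent of $p$. No prime is excluded,
which is essential for their proof of Lusztig's conjectures on unipotent
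and nilpotent pieces.

The nullcone is one fibre of the quotient map. In this paper we ask the
same question about the quotient itself, for any smooth scheme in place
of a module.

\subsection{}
Finitely many primes can always be discarded by generic base change. At
the remaining primes the geometry of the action really changes. For
example, a general closed orbit of $\SL_2$ on $\mathfrak{sl}_2$ has a
torus as stabiliser when $p=0$, whereas for $p=2$ every closed orbit is a
point. Luna's slice theorem \cite{Lu1} is available in characteristic $p$
only under extra hypotheses \cite{BR}. Moreover, every reductive group
which is not linearly reductive has a ring of invariants which is not
Cohen--Macaulay \cite{Kemper}.

The closest earlier result is due to de Cataldo, Fernandez Herrero and
Ib\'a\~nez N\'u\~nez \cite{CFI}. They work over a field and assume that
the stabilisers of closed orbits are {\em linearly} reductive. They prove
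a relative slice theorem, deduce that the quotients of a smooth family
are equisingular, and conclude that in a proper family the rational
cohomology and intersection cohomology are locally constant. In
characteristic $p>0$ their hypothesis excludes every stabiliser of a
closed orbit which contains an element of order $p$. It therefore fails
for most of the classical moduli problems, including vector bundles of
rank $2$ and degree $0$ on a curve.

\subsection{}\label{main}
For an $R$-scheme $Y$ let $\bar\imath\colon Y_\k\to Y_{\bar R}$ and
$\bar\jmath\colon Y_{\bar K}\to Y_{\bar R}$ be the inclusions, and let
$R\Psi=\bar\imath^*R\bar\jmath_*$ be the functor of nearby cycles. A
bounded below complex $\cF$ on $Y$ is {\em locally acyclic} if the map
$\cF|_{Y_\k}\to R\Psi(\cF|_{Y_{\bar K}})$ is an isomorphism. Our main
result says that the smooth base change theorem survives the passage to
an arbitrary reductive quotient.

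\begin{theorem}
Let $X\to Y=X\git G$ be a reductive quotient, with $X$ smooth over $R$.
\begin{enumerate}[{\em (i)}]
\item The constant sheaf $\Z/\ell^m$ on $Y$ is locally acyclic for all
$m$.
\item We have $R\Psi(\IC_{Y_{\bar K}})\cong\IC_{Y_\k}$.
\item Suppose that $Y$ is proper over $R$. Then
\[
H^*(Y_\k,\Lambda)\cong H^*(Y_{\bar K},\Lambda)
\quad(\Lambda=\Z/\ell^m,\ \Z_\ell),\qquad
\IH^*(Y_\k)\cong\IH^*(Y_{\bar K}),
\]
the first as rings, and the inertia group acts trivially on these
groups. If $Y$ is connected, then the fundamental groups of $Y_\k$ and
$Y_{\bar K}$ have the same prime-to-$p$ quotient.
\end{enumerate}
\end{theorem}

Here $Y_{\bar K}=X_{\bar K}\git G_{\bar K}$, and $X_\k\git G_\k\to Y_\k$
is a universal homeomorphism. So the theorem compares the actual
quotients of the two fibres.

\begin{corollary}
Let $S$ be a connected noetherian scheme on which $\ell$ is invertible.
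Let $X\to Y$ be a reductive quotient over $S$, with $X$ smooth and $Y$
proper. Then the $\Z_\ell$-cohomology ring and the intersection Betti
numbers of $X_s\git G_s$ do not depend on the geometric point $s$ of $S$.
\end{corollary}

This applies to the GIT moduli space of hypersurfaces of any degree and
dimension. After lifting the curve, it also applies to the moduli space
of semistable vector bundles of any rank and degree on a smooth
projective curve; see \cite{Lan} for its construction in mixed
characteristic. Betti numbers and intersection Betti numbers of such
spaces computed over $\C$, for instance by Kirwan's methods
\cite{Kir,Kir2}, are therefore valid in every characteristic.

\begin{rmk}
The theorem concerns the topology away from $p$. We make no claim about
$p$-torsion, about singular $X$, or about intersection cohomology with
finite coefficients.
\end{rmk}

\subsection{}\label{slice}
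Two basic theorems on complex quotients are Luna's slice theorem and the
theorem of Kraft, Petrie and Randall \cite{KPR} that quotients of acyclic
affine varieties are acyclic. The latter rests on Oliver's proof of the
Conner conjecture \cite{Oli}. The following holds in all
characteristics.

\begin{theorem}
Let a reductive group $G$ act on a smooth affine variety $X$ over $\k$,
and put $Y=X\git G$.
\begin{enumerate}[{\em (i)}]
\item Let $x\in X$ have closed orbit, image $y\in Y$ and reduced
stabiliser $H$. Put $M=T_xX/T_x(Gx)$. Then for $\Lambda=\F_\ell$ or $\E$
there are isomorphisms of graded vector spaces
\[
H^*_{\{y\}}(Y,\Lambda)\cong H^*_{\{0\}}(M\git H,\Lambda),\qquad
\cH^*(\IC_Y)_y\cong\cH^*(\IC_{M\git H})_0 .
\]
\item If $H^*(X,\F_\ell)=\F_\ell$, then $H^*(Y,\F_\ell)=\F_\ell$.
\end{enumerate}
\end{theorem}

In (i) the orbit map may be inseparable, and $T_x(Gx)$ need not have an
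$H$-stable complement.

\subsection{}\label{modules}
We now return to the setting of Subsection~\ref{setup}.

\begin{theorem} The following hold.
\begin{enumerate}[{\em (i)}]
\item Let $V$ be any rational module for $G=\mathfrak G_\k$ with the same
weight multiplicities as $V'$. Then $\PP(V)\git G$ and $\PP(V')\git G'$
have isomorphic $\Z_\ell$-cohomology rings and equal intersection Betti
numbers.
\item There is a polynomial $m_{V'}(t)\in\Z[t]$ such that
$(V_\Z\otimes\F_q)\git\mathfrak G_{\F_q}$ has exactly $m_{V'}(q)$
rational points, for every admissible lattice $V_\Z\subset V'$ and every
prime power $q$.
\item Suppose that $\C[V']^{G'}$ is a polynomial ring in $d$ variables.
Then $m_{V'}(t)=t^d$. Moreover $(V_\Z\otimes\k)\git G$ is an
$\F_\ell$-homology manifold, that is, its dualising complex is
$\F_\ell[2d]$.
\end{enumerate}
\end{theorem}

The count in \cite{CP} generalises Steinberg's count of unipotent
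elements. Parts (ii) and (iii) play the same role for his count of
semisimple classes \cite{St}.

\subsection{}
We outline the proof. Let $\varpi\colon[X/G]\to Y$ be the map from the
quotient stack. In Section~\ref{stack} we show that the stalks of
$R\varpi_*\F_\ell$ are the cohomology rings of the classifying stacks of
the stabilisers, and that this complex is locally acyclic. It differs
from $\F_\ell$ only where the stabiliser has an element of order $\ell$.
On that locus both complexes are resolved by the fixed loci of elementary
abelian $\ell$-subgroups, thanks to a theorem of Webb on finite groups
(Section~\ref{webbsec}). These subgroups lift to $R$ and have smooth
fixed loci, even when the stabilisers containing them have neither
property. The Kempf--Rousseau theory (Section~\ref{fixsec}) lets us
arrange that the quotients of these fixed loci have smaller dimension
than $Y$. The induction is carried out in Section~\ref{van}.
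Section~\ref{icsec} treats intersection complexes, and
Section~\ref{appl} contains the applications to slices and modules.

\section{Fixed points and the Kempf--Rousseau theory}\label{fixsec}

In this section and the next, $S$ is the spectrum of a field or of $R$.

\subsection{}\label{facts}
We use the following properties of a reductive quotient $X\to Y$; see
\cite{Ses} and \cite[Main Theorem and \S9]{Alp}.
\begin{enumerate}[(a)]
\item The quotient commutes with flat base change, and with arbitrary
base change up to a universal homeomorphism.
\item A finite equivariant morphism $X'\to X$ induces a finite morphism
$X'\git G\to Y$.
\item The fibre over a geometric point $y$ of $Y$ contains a unique
closed orbit $Gx$. The reduced stabiliser of $x$ is reductive. We denote
it by $H_y$.
\item If $G$ is a closed subgroup of a reductive group $G_1$, then
$G_1/G$ is affine. Hence $G_1\times^GX\to Y$ is a reductive quotient for
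$G_1$, with the same quotient stack.
\end{enumerate}
By (d) we may replace $G$ by $\GL_n$ or $\SL_n$ whenever we wish. This
preserves the smoothness of $X$ and the groups $H_y$. If $X$ is smooth
over $S$, then $Y$ is normal and flat over $S$. If $X$ is also affine,
then it embeds equivariantly as a closed subscheme of a $G$-module which
is free of finite rank.

\subsection{}\label{kempf}
Let a connected reductive group $G$ act on an affine variety over an
algebraically closed field. Let $C$ be a closed $G$-stable subset which
meets $\overline{Gx}$. Kempf \cite[\S3]{Kempf} shows that there is a
parabolic subgroup containing the stabiliser of $x$, each of whose Levi
subgroups centralises a cocharacter $\lambda$ with
$\lim_{t\to0}\lambda(t)x\in C$. A torus or finite $\ell$-subgroup of a
parabolic subgroup lies in a Levi subgroup. This gives the following.

\begin{lemma}
If $x$ is fixed by a torus or finite $\ell$-group $P\subset G$, then the
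closure of $Z_G(P)x$ meets $C$.
\end{lemma}

\subsection{}\label{fix}
We consider subgroups $P\subset G$ of two kinds.
\begin{enumerate}[(A)]
\item $G$ is split and connected, and $P$ is a subtorus of a split
maximal torus $T$.
\item $S$ is $\Spec R$ or $\Spec\k$, $G=\GL_n$, and $P$ is a finite
$\ell$-subgroup of $G(S)$.
\end{enumerate}
In case (B) the group algebra of $P$ over $S$ is a product of matrix
algebras. So the conjugacy classes of embeddings of a finite $\ell$-group
into $\GL_n$ are the same over $S$ as over each geometric point of $S$.
In both cases $L=Z_G(P)$ is split, connected and reductive, and
$N_G(P)/L$ is a finite constant group. If $X$ is smooth over $S$, then so
is $X^P$ by \cite[Proposition A.8.10]{CGP}.

Over a field the next result is contained in work of Luna \cite{Lu2},
Richardson \cite{Ri} and Bate, Geranios and Martin \cite{BGM}.

\begin{lemma}
Let $X$ be smooth over $S$, and let $N$ be an open subgroup of $N_G(P)$
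containing $L$ with $N/L$ finite.
\begin{enumerate}[{\em (i)}]
\item The morphism $\nu\colon X^P\git N\to Y$ is finite.
\item Let $y$ be a geometric point of $Y$ with closed orbit $Gx$. The
closed $N$-orbits of $X^P$ over $y$ are precisely the $N$-orbits in
$(Gx)^P$.
\item If $N=N_G(P)$, these orbits correspond to the $H_y$-classes of
subgroups $Q\subset H_y$ which are $G$-conjugate to $P$. The
corresponding reduced stabiliser is isomorphic to $N_{H_y}(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii) we may take $N=L$, and assume that $X$ is closed in a
$G$-module $V$.

(i) By \ref{facts}(b) it suffices to show that the finitely generated
graded algebra $\mathcal O(V^P)^L$ is finite over $\mathcal O(V)^G$. By
the graded Nakayama lemma, this holds provided that, on each geometric
fibre, every $G$-unstable vector of $V^P$ is $L$-unstable. That is
Lemma~\ref{kempf} with $C=\{0\}$.

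(ii) By Lemma~\ref{kempf} with $C=Gx$, a closed $L$-orbit over $y$ lies
in $Gx$. For the converse, note that $G/H_y\to Gx$ is a homeomorphism.
Let $z\in(G/H_y)^P$ have stabiliser $H$. The tangent space to $(G/H_y)^P$
at $z$ is $(\Lie G/\Lie H)^P$. Since $P$ is linearly reductive,
$\Lie L=(\Lie G)^P$ maps onto it. So every $L$-orbit in $(G/H_y)^P$ is
open. Hence these orbits are finite in number and closed.

(iii) The correspondence sends $gx\in(Gx)^P$ to $Q=g^{-1}Pg$.
\end{proof}

\subsection{}\label{reduce}
The following reduction is modelled on the theorem of Luna and Richardson
\cite{LR}.

\begin{proposition}
Let $S$ be $\Spec R$ or $\Spec\k$, let $X$ be smooth over $S$, and let
$Y$ be connected. There is a reductive quotient $X'\to Y'$, with $X'$
smooth over $S$, and a finite universal homeomorphism $Y'\to Y$, such
that the group $H_{y'}$ at the geometric generic point of $Y'$ is finite
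of order prime to $\ell$.
\end{proposition}

\begin{proof}
Take $G=\GL_n$. Let $y$ be the geometric generic point of $Y$, and put
$H=H_y$. Let $P$ be a maximal torus of $H$ if $\dim H>0$, and a Sylow
$\ell$-subgroup otherwise. After conjugation $P$ comes from a subgroup
of type (A) or (B) over $S$. Put $N=N_G(P)$.

Any subgroup of $H$ which is $G$-conjugate to $P$ is $H$-conjugate to
$P$. So by Lemma~\ref{fix} the finite morphism $X^P\git N\to Y$ has just
one point over $y$. Its source is normal. Hence exactly one connected
component $Y'$ of the source dominates $Y$, and the extension of function
fields is purely inseparable. As $Y$ is normal, $Y'\to Y$ is a universal
homeomorphism.

The preimage $X'$ of $Y'$ in $X^P$ is smooth, and $Y'=X'\git(N/P)$. The
group attached to the geometric generic point of $Y'$ is $N_H(P)/P$. It
is finite if $P$ is a maximal torus, and has order prime to $\ell$ if $P$
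is a Sylow subgroup. So it suffices to apply the construction twice.
\end{proof}

\section{The cohomology of the quotient map}\label{stack}

In this section $\Lambda=\Z/\ell^m$. We write $H^*_G(X)$ for
$H^*([X/G],\Lambda)$, and $T\subset B$ for the standard torus and Borel
subgroup of $\SL_n$.

\subsection{}\label{contract}
We begin with a single fibre.

\begin{lemma}
Let a reductive group $G$ act on an affine scheme $X$ of finite type over
an algebraically closed field, with a unique closed orbit $O$. Then
$H^*_G(X)\to H^*_G(O)$ is an isomorphism.
\end{lemma}

\begin{proof}
Take $G=\SL_n$. Embed $X$ in a module $V$, and choose an equivariant
morphism $\phi$ from $X$ to a module $W$ with $\phi^{-1}(0)=O$ as sets.
For a dominant cocharacter $\lambda$ of $T$ put
\[
A_\lambda=\{x\in X\mid \lim_{t\to0}\lambda(t)x\text{ exists and lies in }O\}
=X\cap V_{\lambda\ge0}\cap\phi^{-1}(W_{\lambda>0}).
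\]
These sets are closed and $B$-stable, and only finitely many of them are
distinct. Taking one copy of each, we get a proper morphism
$\rho\colon\bigsqcup G\times^BA_\lambda\to X$. It is surjective by
Kempf's theorem.

Let $\cF$ be a constructible equivariant complex on $X$, in degrees
$\ge0$, with $\cF|_O=0$. We claim that $H^i_G(X,\cF)=0$ for all $i$. The
cocharacter $\lambda$ contracts $A_\lambda$ onto its fixed locus, which
lies in $O$. So $H^*(A_\lambda,\cF)=0$ by the contraction principle for
$\Gm$-equivariant complexes \cite{Br,Rz}. Hence
$H^*_B(A_\lambda,\cF)=0$, that is, $H^*_G(X,R\rho_*\rho^*\cF)=0$.

Let $\cF'$ be the cone of $\cF\to R\rho_*\rho^*\cF$. As $\rho$ is proper
and surjective, $\cF'$ again lies in degrees $\ge0$ and vanishes on $O$.
Since $H^i_G(X,\cF)\cong H^{i-1}_G(X,\cF')$, the claim follows by
induction on $i$. Now take $\cF=\Lambda_{X\setminus O}$.
\end{proof}

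\subsection{}\label{approx}
Next we approximate $\varpi$ by proper morphisms. This idea is used for
quivers in \cite{DM} and for good moduli spaces in \cite{Kin}. Removing
strictly semistable points by means of a flag variety is also a known
device; cf.\ \cite{Tel}.

Let $G=\SL_n$ with $n\ge2$, and fix $c\ge1$. Let $W$ be the $G$-module of
$n\times(n+c)$ matrices. Put $F=\PP(W)\times G/B$, and let $F^0\subset F$
be the open subset where the matrix has rank $n$. Its complement is
stratified by the rank, and the strata are smooth over $S$ of codimension
greater than $c$.

\begin{lemma}
Let $X$ be affine and smooth over $S$. There is a $G$-stable open subset
$Z$ with $X\times F^0\subset Z\subset X\times F$ such that $[Z/G]\to Y$
is proper.
\end{lemma}

\begin{proof}
Embed $X$ in a module $V$. Let $\epsilon_1,\dots,\epsilon_n$ be the
weights of $W$; their convex hull is a neighbourhood of $0$. Call a
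subspace of $X^*(T)\otimes\Q$ {\em special} if it is proper and is
spanned by some roots and some weights of $V$. There are finitely many
such subspaces. So we can choose a regular dominant weight $\eta$ and an
integer $a>0$ such that
\begin{enumerate}
\item no $a\epsilon_i+\eta$ lies in a special subspace;
\item for each weight $\chi$ of the Weyl module $V(\eta)$, the convex
hull of the $a\epsilon_i+\chi$ contains $0$.
\end{enumerate}
Indeed, it suffices to take $\eta/a$ small and general. Let $\mathcal L$
be the ample bundle on $X\times F$ defined by the map
$F\to\PP(W^{\otimes a}\otimes V(\eta))$ which sends $([w],gB)$ to
$[w^{\otimes a}\otimes gv_\eta]$. Let $Z$ be its semistable locus. Then
$Z\git G$ is projective over $Y$. A matrix of rank $n$ has no zero row,
so (2) and the Hilbert--Mumford criterion give $X\times F^0\subset Z$.

Suppose that a geometric point $z$ of $Z$ is fixed by a non-trivial
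torus. After conjugation $z=(x,[w],B)$ and the torus lies in $T$. The
weights occurring in $x$ and the differences of the weights occurring in
$w$ then span a special subspace $\Gamma$. The subtorus of $T$
annihilated by $\Gamma$ fixes $z$. It acts trivially on $\mathcal L_z$,
because $z$ is semistable. Hence $a\epsilon_i+\eta\in\Gamma$ for some
$i$, contrary to (1).

By \ref{facts}(c) the closed orbits in the geometric fibres of $Z$ have
finite stabilisers, and therefore so do all orbits. Thus $Z$ consists of
stable points, and $[Z/G]\to Z\git G$ is proper; see \cite[\S8]{Alp}.
\end{proof}

\subsection{}\label{stalk}
We can now compute the stalks of $R\varpi_*\Lambda$.

\begin{proposition}
Let $X\to Y$ be a reductive quotient with $X$ smooth over $S$. For every
geometric point $y$ of $Y$, restriction to the closed orbit gives an
isomorphism $(R^i\varpi_*\Lambda)_y\cong H^i(BH_y,\Lambda)$.
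\end{proposition}

\begin{proof}
We may take $Y$ affine and $G=\SL_n$. Choose $c$ with $i\le2c$ and let
$Z$ be as in Lemma~\ref{approx}. Let $Y'$ be either $y$ or the strict
localisation of $Y$ at $y$. By the projective bundle formula,
$H^i_G(X_{Y'})$ is a natural direct summand of $H^i_G(X_{Y'}\times F)$.
By relative purity the composite
\[
H^i_G(X_{Y'}\times F)\longrightarrow H^i_G(Z_{Y'})\longrightarrow
H^i_G(X_{Y'}\times F^0)
\]
is bijective. So the restriction map
$(R^i\varpi_*\Lambda)_y\to H^i_G(X_y)$ is a retract of the corresponding
map for $Z$. The latter is bijective by the proper base change theorem
for stacks \cite{Ols}. Finally $H^i_G(X_y)=H^i_G(Gx)=H^i(BH_y,\Lambda)$,
by Lemma~\ref{contract} and because $G/H_y\to Gx$ is a universal
homeomorphism.
\end{proof}

In a bounded range of degrees $R\varpi_*$ is the direct image from a
scheme of finite type, namely a finite-dimensional approximation to the
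Borel construction. So the sheaves $R^i\varpi_*\Lambda$ are constructible
\cite{Del}, and the proposition also holds with coefficients in $\E$.

\begin{corollary}
If $X$ is smooth over $R$, then $R\varpi_*\Lambda$ is locally acyclic.
\end{corollary}

\begin{proof}
By the proposition, $R\varpi_*\Lambda$ commutes with base change to the
integral closure of $R$ in any finite extension of $K$. Hence it commutes
with base change to $\bar R$. On the smooth stack $[X/G]_{\bar R}$ we
have $R\bar\jmath_*\Lambda=\Lambda$ by smooth base change. Therefore
$R\bar\jmath_*\bar\jmath^*R\varpi_*\Lambda=R\varpi_*\Lambda$ on
$Y_{\bar R}$.
\end{proof}

\section{A modification of Webb's theorem}\label{webbsec}

\subsection{}\label{webb}
For a group $\Gamma$ let $\cA_r(\Gamma)$ be the set of strictly
increasing chains $E_0<\dots<E_r$ of non-trivial elementary abelian
$\ell$-subgroups. Omitting a term makes $\cA_\bullet(\Gamma)$ a
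semi-simplicial $\Gamma$-set.

\begin{theorem}{\em (Webb \cite{Webb})}
Let $\Gamma$ be a finite group of order divisible by $\ell$. For each
$i\ge0$ the following sequence is exact:
\[
0\to H^i(\Gamma,\F_\ell)\to H^i_\Gamma(\cA_0(\Gamma),\F_\ell)\to
H^i_\Gamma(\cA_1(\Gamma),\F_\ell)\to\cdots .
\]
\end{theorem}

For $i=0$ this says that the orbit space of the complex of chains is
$\F_\ell$-acyclic. We also need the theorem of Friedlander and Mislin
\cite[\S2]{FM}: for a linear algebraic group $N$ over $\overline\F_p$
with $p\ne\ell$, the natural map
$H^*(BN,\F_\ell)\to H^*(N(\overline\F_p),\F_\ell)$ is bijective. (The
disconnected case follows from the connected one by the
Hochschild--Serre spectral sequence.)

\subsection{}\label{webbalg}
Let $H$ be a reductive group over an algebraically closed field $\Omega$.
It has finitely many orbits on $\cA_r(H)$. This is clear for $\GL_n$, and
follows for $H\subset\GL_n$ from the tangent space argument in
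Lemma~\ref{fix}(ii). We regard $\cA_r(H)$ as the disjoint union of the
varieties $H/N_H(E_\bullet)$. The next result is an algebraic counterpart
of the decompositions for compact Lie groups in \cite{Slo}.

\begin{proposition}
If $H$ has an element of order $\ell$, then for each $i\ge0$ the
following sequence is exact:
\[
0\to H^i(BH,\F_\ell)\to H^i_H(\cA_0(H),\F_\ell)\to
H^i_H(\cA_1(H),\F_\ell)\to\cdots .
\]
\end{proposition}

\begin{proof}
Fix $i$. The group $H$, representatives of its finitely many classes of
chains, their normalisers and the face maps are all defined over a
finitely generated $\Z[1/\ell]$-subalgebra $A$ of $\Omega$. Chains are
parametrised by tuples of elements of $H$ of bounded length. So by
Chevalley's constructibility theorem, after localising $A$, our chains
represent the classes without repetition in every geometric fibre.
Localising again and using generic base change \cite{Del}, we may assume
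that the sequence is the same for all geometric fibres. Passing to a
closed point of $\Spec A$, we may therefore take $\Omega$ to be the
algebraic closure of a finite field.

Now $\Gamma=H(\Omega)$ is a directed union of finite groups of order
divisible by $\ell$. By the theorem of Friedlander and Mislin and
Shapiro's lemma, our sequence is dual to
\[
\cdots\to H_i(\Gamma,\F_\ell[\cA_1(\Gamma)])\to
H_i(\Gamma,\F_\ell[\cA_0(\Gamma)])\to H_i(\Gamma,\F_\ell)\to0 .
\]
This is the direct limit of the corresponding sequences for the finite
subgroups, and those are exact by Theorem~\ref{webb}.
\end{proof}

\section{Vanishing cycles in arbitrary characteristic}\label{van}

In this section $\Lambda=\F_\ell$.

\subsection{}\label{resol}
Let $S$ be $\Spec R$ or $\Spec\k$, let $G=\GL_n$, and let $X$ be affine
and smooth over $S$. Let $\cA_r=\bigsqcup G/N_G(E_\bullet)$ be the
$S$-scheme of chains $E_0<\dots<E_r$ in $G$. It is empty for $r\ge n$.
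Put
\[
X_r=\{(x,E_\bullet)\in X\times\cA_r\mid E_r\text{ fixes }x\}
=\bigsqcup G\times^{N_G(E_\bullet)}X^{E_r}.
\]
The $X_r$ are smooth and affine, and they form a semi-simplicial
$G$-scheme over $X$. Put $Y_r=X_r\git G$, and let
$\nu_r\colon Y_r\to Y$ and $\varpi_r\colon[X_r/G]\to Y$ be the natural
maps.

By Lemma~\ref{fix}, each $\nu_r$ is finite. The image $\Sigma$ of $\nu_0$
is the closed set of those $y$ for which $H_y$ has an element of order
$\ell$, and it contains the images of all $\nu_r$. Put
$U=Y\setminus\Sigma$. For $y\in U$ the reductive group $H_y$ contains no
non-trivial torus, so it is finite of order prime to $\ell$. By
Proposition~\ref{stalk},
\begin{equation}\label{e1}
(R\varpi_*\Lambda)_U=\Lambda_U .
\end{equation}

\begin{lemma}
For each $i\ge0$ there is an exact sequence of sheaves
\begin{equation}\label{e2}
0\to(R^i\varpi_*\Lambda)_\Sigma\to R^i\varpi_{0*}\Lambda\to
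R^i\varpi_{1*}\Lambda\to\dots\to R^i\varpi_{n-1,*}\Lambda\to0 .
\end{equation}
The complex $(R\varpi_*\Lambda)_\Sigma$ has a finite filtration with
quotients $R\varpi_{r*}\Lambda[-r]$.
\end{lemma}

\begin{proof}
Let $y$ be a geometric point of $\Sigma$ with closed orbit $Gx$, and put
$H=H_y$. By Lemma~\ref{fix}(ii), the union of the closed orbits of $X_r$
over $y$ is the full preimage of $Gx$. Up to a universal homeomorphism
this is $G\times^H\cA_r(H)$. Apply Proposition~\ref{stalk} to $X_r$. As
$\nu_r$ is finite, we find that restriction gives isomorphisms
\[
(R^i\varpi_{r*}\Lambda)_y\cong H^i_H(\cA_r(H),\Lambda).
\]
They commute with the face maps. So (\ref{e2}) is exact by
Proposition~\ref{webbalg}.

Let $\mathcal K$ be the derived direct image of $\Lambda$ from the
semi-simplicial stack $[X_\bullet/G]$ to $Y$. It is supported on $\Sigma$
and has a finite filtration with the stated quotients. The augmentation
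induces a map $(R\varpi_*\Lambda)_\Sigma\to\mathcal K$. This is an
isomorphism, by (\ref{e2}) and the spectral sequence of the filtration.
\end{proof}

\subsection{}
We are ready for the main induction. Locally acyclic complexes are closed
under cones, direct summands and finite direct images. The property is
local on $Y$ and is unaffected by universal homeomorphisms.

\begin{proof}[Proof of Theorem~\ref{main}(i)]
By d\'evissage we may take $m=1$. We use induction on $\dim Y_K$, the
case of empty $Y$ being trivial. We may assume that $Y$ is affine and
connected, hence irreducible, and that $G=\GL_n$. By
Proposition~\ref{reduce} we may also assume that the generic point of $Y$
does not lie in $\Sigma$. Then $\dim(Y_r)_K<\dim Y_K$ for all $r$.

By induction each sheaf $R^0\varpi_{r*}\Lambda=\nu_{r*}\Lambda$ is
locally acyclic. Taking $i=0$ in (\ref{e2}), we see that $\Lambda_\Sigma$
is locally acyclic.

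By Corollary~\ref{stalk}, applied to $X$ and to the $X_r$, the complexes
$R\varpi_*\Lambda$ and $R\varpi_{r*}\Lambda$ are locally acyclic. So is
$(R\varpi_*\Lambda)_\Sigma$, by Lemma~\ref{resol}. By (\ref{e1}) there is
a distinguished triangle
\begin{equation}\label{e3}
\Lambda_U\longrightarrow R\varpi_*\Lambda\longrightarrow
(R\varpi_*\Lambda)_\Sigma\longrightarrow .
\end{equation}
Hence $\Lambda_U$ is locally acyclic. Since $\Lambda$ is an extension of
$\Lambda_\Sigma$ by $\Lambda_U$, the proof is complete.
\end{proof}

\subsection{}\label{cover}
The same principle applies to coverings.

\begin{proposition}
Let $X\to Y$ be a reductive quotient with $X$ smooth over $R$, and let
$A$ be a finite group of order invertible in $\k$. Every $A$-torsor on
$Y_{\bar K}$ extends uniquely to $Y_{\bar R}$.
\end{proposition}

\begin{proof}
Take $G=\GL_n$. The scheme $Y$ stays normal when $R$ is replaced by its
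integral closure in a finite extension of $K$. This gives uniqueness, and
lets us assume that the torsor is defined over $K$. Pull it back to
$X_K$, and let $X'$ be the normalisation of $X$ in the result. After a
further extension of $K$, Abhyankar's lemma and the purity of the branch
locus show that $X'\to X$ is an $A$-torsor. The action of $G$ lifts to
$X'$ and commutes with $A$. Put $Y'=X'\git G$. Then $Y'/A=Y$ and $Y'_K$
is the given torsor. It remains to show that $A$ acts freely on $Y'(\k)$.

Suppose that $a\in A$ has prime order $l$ and fixes a point of $Y'(\k)$.
Then $a$ preserves the closed $G$-orbit $Gx'$ above this point. So the
stabiliser of $x'$ in $G\times\langle a\rangle$ maps onto
$\langle a\rangle$. A semisimple preimage of $a$ lies in a diagonalisable
subgroup of this stabiliser, so there is also a preimage $(g,a)$ of
$l$-power order. Lift $g$ to an element of $G(R)$ of the same order. The
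fixed scheme of $(g,a)$ on $X'$ is non-empty and smooth over $R$, so it
has a $\bar K$-point. The image of that point in $Y'_{\bar K}$ is fixed
by $a$. This is impossible, as $Y'_{\bar K}$ is a torsor.
\end{proof}

\subsection{}
We now use Lemma~\ref{resol} globally. Call a variety {\em acyclic} if it
has the $\F_\ell$-cohomology of a point.

\begin{proof}[Proof of Theorem~\ref{slice}(ii)]
By Smith theory for \'etale cohomology \cite[\S7]{Ser}, $X^Q$ is acyclic
for each finite $\ell$-subgroup $Q$ of $G$. The same follows for a torus,
since it has the same fixed points as its $\ell^m$-torsion subgroup for
large $m$.

Embed $G$ in $\GL_n$ and apply Subsections~\ref{reduce} and \ref{resol}
to $\GL_n\times^GX$. The orbits of $Z_{\GL_n}(P)$ on $(\GL_n/G)^P$ are
open, as in Lemma~\ref{fix}(ii). It follows that each step of
Proposition~\ref{reduce} replaces $(G,X)$ by a pair $(N_G(Q)/Q,X^Q)$,
which again satisfies our hypothesis. It also follows that
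$[X_r/\GL_n]$ is the disjoint union of the stacks
$[X^{E_r}/N_G(E_\bullet)]$, over the classes of chains in $G$.

We may thus assume that $\Sigma\ne Y$. By induction on $\dim Y$, the
components of each $Y_r$ are acyclic. Therefore
\[
H^*(Y_r,\Lambda)=H^0_G(\cA_r(G)),\qquad
H^*_{\GL_n}(X_r)=H^*_G(\cA_r(G)),\qquad H^*_G(X)=H^*(BG).
\]
If $G$ has no element of order $\ell$, then $U=Y$ and (\ref{e1}) gives
the result. Otherwise apply Proposition~\ref{webbalg} to $G$. Together
with Lemma~\ref{resol} it shows that $\Sigma$ is acyclic, and that the
second map in (\ref{e3}) is an isomorphism on global cohomology. Hence
$H^*(Y,\Lambda_U)=0$, and $Y$ is acyclic.
\end{proof}

\section{Intersection complexes}\label{icsec}

\subsection{}\label{rank}
Let $S$ be the spectrum of a field or of $R$. Let $G$ be split and
connected, with split maximal torus $T$, and let $X\to Y$ be a reductive
quotient with $X$ smooth over $S$. Write $Y^r$ for the set of $y$ such
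that $H_y$ has rank $r$.

Locally over $Y$ we can embed $X$ in a module $V$. A maximal torus of
$H_y$ is then conjugate to the largest subtorus of $T$ killed by some set
of weights of $V$. So there is a finite set $\cD$ of pairwise
non-conjugate subtori of $T$ such that a maximal torus of any $H_y$ is
conjugate to a member of $\cD$. For $D\in\cD$ put $L_D=Z_G(D)$ and
$Y_D=X^D\git(L_D/D)$. Let $\nu_D\colon Y_D\to Y$ be the finite morphism
of Lemma~\ref{fix}.

That lemma shows that $\bigcup_{s\ge r}Y^s$ is the union of the images of
the $\nu_D$ with $\dim D\ge r$, so it is closed. It also shows that
$\nu_D^{-1}(Y^r)=Y_D^0$ when $\dim D=r$, where $Y_D^0$ is formed with
respect to the group $L_D/D$.

\begin{lemma}
The sheaf $(R^i\varpi_*\E)_{Y^r}$ vanishes for odd $i$. For $i=2j$ it is
a direct summand of a finite direct sum of sheaves
$\nu_{D*}\big(\E(-j)_{Y_D^0}\big)$ with $\dim D=r$.
\end{lemma}

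\begin{proof}
Restrict from $[X/G]$ to the disjoint union of the stacks $[X^D/N_G(D)]$
with $\dim D=r$. By Lemma~\ref{fix} and Proposition~\ref{stalk}, the
induced map on stalks at $y\in Y^r$ is
\[
H^i(BH_y,\E)\longrightarrow H^i(BN_{H_y}(D),\E),
\]
where $D$ is a maximal torus of $H_y$. This is an isomorphism, as both
sides are the invariants of $N_{H_y}(D)$ in $H^i(BD,\E)$. The morphism
$[X^D/L_D]\to[X^D/N_G(D)]$ is finite and \'etale. So over $Y^r$ our sheaf
is a direct summand of the sum of the $i$-th direct images of $\E$ from
the $[X^D/L_D]$.

Now consider $[X^D/L_D]\to Y_D$ over $Y_D^0$. The stabilisers of closed
orbits there contain $D$ as a central subgroup of finite index. So the
stalks of the direct image are $H^*(BD,\E)$. Choose characters of $L_D$
which restrict to a basis of $X^*(D)\otimes\Q$. The monomials of degree
$j$ in their Chern classes identify the $2j$-th direct image on $Y_D^0$
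with a sum of copies of $\E(-j)$.
\end{proof}

\begin{proposition}
If $X$ is smooth over $R$, then each sheaf $R^i\varpi_*\E$ is locally
acyclic, and so is $\E_{Y^0}$.
\end{proposition}

\begin{proof}
We use induction on the rank of $G$. If $\dim D\ge1$, then $L_D/D$ has
smaller rank. So by the lemma $(R^i\varpi_*\E)_{Y^r}$ is locally acyclic
for all $i$ and all $r\ge1$. For $i>0$ the sheaf $R^i\varpi_*\E$ vanishes
on $Y^0$, so it is locally acyclic. For $i=0$ we see that
$\E_{Y\setminus Y^0}$ is locally acyclic. The sheaf $\E$ is locally
acyclic by Theorem~\ref{main}(i), and hence so is $\E_{Y^0}$.
\end{proof}

\subsection{}\label{summand}
The sheaves $R^i\varpi_*\E$ control the intersection complex; compare
\cite{Kir2} and \cite{Kin}.

\begin{lemma}
Let $X\to Y$ be a reductive quotient over an algebraically closed field,
with $X$ smooth and affine. Each sheaf $\cH^i(\IC_Y)$ is a direct summand
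of a finite direct sum of sheaves $R^j\varpi_*\E$.
\end{lemma}

\begin{proof}
We may take $G=\SL_n$ and $X$ connected. Choose $c$ with $i\le2c$, and
let $g\colon[Z/G]\to Y$ be the proper surjective morphism of
Lemma~\ref{approx}. The complement of $Z$ in the smooth variety
$X\times F$ has codimension greater than $c$. By purity and the
projective bundle formula, $R^ig_*\E$ is a finite direct sum of sheaves
$R^j\varpi_*\E$. So it suffices to show that $\IC_Y$ is a direct summand
of $Rg_*\E$.

By \cite{Ols} and \cite{dJ} there is a proper surjective morphism $h$
from a smooth connected quasi-projective variety to $[Z/G]$. Since
$[Z/G]$ is smooth, the map $\E\to Rh_*\E$ is split: multiply by a
suitable power of an ample class and apply the Gysin map. Thus $Rg_*\E$
is a direct summand of $R(gh)_*\E$. By the decomposition theorem
\cite{BBD}, it is a direct sum of shifted simple perverse sheaves. On a
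dense open subset of $Y$ the sheaf $R^0g_*\E$ is a semisimple local
system containing $\E$. So one of the summands is $\IC_Y$.
\end{proof}

\subsection{}\label{finish}
We now complete the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}(ii) and (iii)]
We may assume that $Y$ is connected. Then its non-empty fibres are
equidimensional of the same dimension $d$. Put
$\mathcal J=R\Psi(\IC_{Y_{\bar K}})$.

By Lemma~\ref{summand} and Proposition~\ref{rank}, each
$\cH^i(\IC_{Y_{\bar K}})$ is, locally on $Y$, a direct summand of the
restriction of a locally acyclic sheaf. So its nearby cycles are
concentrated in degree $0$. It follows that
\[
\cH^i(\mathcal J)=R^0\Psi\big(\cH^i(\IC_{Y_{\bar K}})\big)
\quad\text{for all }i .
\]
As $Y_{\bar K}$ is normal, $\cH^0(\IC_{Y_{\bar K}})=\E$. Hence
$\cH^0(\mathcal J)=\E$ by part (i). For $i>0$ the support of
$\cH^i(\mathcal J)$ lies in the special fibre of the closure of the
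support of $\cH^i(\IC_{Y_{\bar K}})$. So it has dimension less than
$d-i$. Finally $\mathcal J[d]$ is Verdier self-dual, because $R\Psi$
commutes with duality \cite[Th\'eor\`eme 4.2]{Ill}. These properties
characterise $\IC_{Y_\k}$, which proves (ii).

The inertia group acts trivially on the nearby cycles of a constant
sheaf, by (i). It therefore acts trivially on $\mathcal J$, since an
endomorphism of $\IC_{Y_\k}$ is determined on a dense open subset. If $Y$
is proper, then $H^*(Y_{\bar K},\cF)=H^*(Y_\k,R\Psi\cF)$, and
$Y_{\bar R}$ and $Y_\k$ have the same finite \'etale coverings. So (iii)
follows from (i), (ii) and Proposition~\ref{cover}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main}]
Any two points of $S$ are joined by a chain of specialisations and
generisations. Each specialisation is realised by a morphism
$\Spec R\to S$, for a suitable $R$. Now use \ref{facts}(a) and
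Theorem~\ref{main}(iii), together with the invariance of cohomology under
extensions of algebraically closed fields.
\end{proof}

\section{Slices and admissible modules}\label{appl}

\subsection{}
We deduce the slice theorem by deforming $X$ to the normal bundle of the
orbit. The last step is a weighted form of a property of Verdier's
specialisation functor \cite{Ver}.

\begin{proof}[Proof of Theorem~\ref{slice}(i)]
Let $I\subset\k[X]$ be the ideal of $Gx$, and put $I^m=\k[X]$ for
$m\le0$. Set
\[
\widetilde X=\Spec\bigoplus_{m\in\Z}I^mt^{-m},\qquad
\widetilde Y=\widetilde X\git G=\Spec\bigoplus_{m\in\Z}(I^m)^Gt^{-m}.
\]
As $X$ and $Gx$ are smooth, $\widetilde X$ is smooth over $\Spec\k[t]$.
Its fibre at $t=0$ is the normal bundle of $Gx$, which receives a finite
universal homeomorphism from $G\times^HM$. So by \ref{facts} there is a
universal homeomorphism from $M\git H$ to the fibre $\widetilde Y_0$. Let
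$i\colon\widetilde Y_0\to\widetilde Y$ and
$j\colon Y\times\Gm\to\widetilde Y$ be the complementary inclusions.

Let $\cG$ be $\Lambda$ or $\IC_Y$, and let $\cG_0$ be the complex of the
same kind on $\widetilde Y_0$. Let $\widetilde\cG$ be the pull-back of
$\cG$ to $Y\times\Gm$, and put $\cF=Rj_*\widetilde\cG$. Apply
Theorem~\ref{main} over $R=\k[[t]]$; nearby cycles do not change on
completing the base \cite{Del}. We get $R\Psi\widetilde\cG=\cG_0$, and
inertia acts trivially by Subsection~\ref{finish}. Now $i^*\cF$ is the
complex of derived invariants of inertia on $R\Psi\widetilde\cG$. The
inertia group is an extension of $\Z_\ell$ by a group of pro-order prime
to $\ell$. So $i^*\cF[1]$ is the cone of the zero endomorphism of
$\cG_0$, that is,
\begin{equation}\label{e4}
i^*\cF\cong\cG_0\oplus\cG_0[-1].
\end{equation}

The grading by $m$ defines an action of $\Gm$ on the normal affine
variety $\widetilde Y$, and $\cF$ is equivariant. The components with
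$m<0$ generate the ideal of $\widetilde Y_0$. As $I^G$ is the maximal
ideal of $y$, those with $m>0$ generate the ideal of a section
$\sigma\colon\mathbb A^1\to\widetilde Y$ extending $\{y\}\times\Gm$. Thus
$0=\sigma(0)$ is the only fixed point, and its attracting and repelling
sets are $\widetilde Y_0$ and the image of $\sigma$. Braden's theorem on
hyperbolic localisation \cite{Br,Rz} gives
\begin{equation}\label{e5}
R\Gamma_{\{0\}}(\widetilde Y_0,i^*\cF)\cong(\sigma^!\cF)_0 .
\end{equation}

Put $C=R\Gamma_{\{y\}}(Y,\cG)$ and
$C_0=R\Gamma_{\{0\}}(\widetilde Y_0,\cG_0)$. By base change,
$\sigma^!\cF$ is the direct image of the constant complex $C$ under
$\Gm\to\mathbb A^1$. Its stalk at $0$ is $C\oplus C[-1]$. So (\ref{e4})
and (\ref{e5}) give $C_0\oplus C_0[-1]\cong C\oplus C[-1]$. Comparing
Poincar\'e polynomials, we find that $C_0\cong C$. For $\cG=\Lambda$ this
is the first assertion. For $\cG=\IC_Y$ it gives the second by duality.
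\end{proof}

\subsection{}
It remains to treat modules. As in \cite{CP}, the point count uses
induction on the rank of the group.

\begin{proof}[Proof of Theorem~\ref{modules}]
(i) Choose an admissible lattice $V_\Z$. Corollary~\ref{main}, over
$\Z[1/\ell]$, proves the statement for the module $V_\Z\otimes\k$. This
module has the same composition factors as $V$. For any $G$-module, the
Rees construction on a composition series gives a $G$-module over $\k[t]$
whose fibres at $1$ and $0$ are the module and its semisimplification.
Applying Corollary~\ref{main} to the two resulting families proves (i).

(ii) We first work over $\Q$, where $V=V_\Z\otimes\Q$ depends only on
$V'$. Put $G=\mathfrak G_\Q$, $X=\PP(V)^{ss}$ and $Y=X\git G$. All
cohomology is taken after base change to $\overline\Q$. Say that a Galois
representation is {\em Tate} if its composition factors have the form
$\E(-j)$ with $j\ge0$. We claim that $H^*(Y,\E)$ and $H^*_c(Y^0,\E)$ are
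Tate.

We use induction on the rank of $G$. A torus which fixes a semistable
point of $\PP(V)$ fixes the corresponding vector. So Lemma~\ref{kempf}
shows that $Y_D=\PP(V^D)\git(L_D/D)$. By induction and Lemma~\ref{rank},
$H^*_c(Y^r,R^i\varpi_*\E)$ is Tate for all $i$ and all $r\ge1$. Hence in
the spectral sequence
\[
H^a(Y,R^i\varpi_*\E)\Longrightarrow H^{a+i}_G(X,\E)
\]
all the rows with $i>0$ are Tate. The abutment is a quotient of
$H^*_G(\PP(V),\E)$ by Kirwan's surjectivity theorem \cite{Kir}, so it is
Tate too. Therefore the remaining row $H^*(Y,\E)$ is Tate. Removing the
strata $Y^r$ with $r\ge1$, we see that $H^*_c(Y^0,\E)$ is Tate as well.
This proves the claim.

Let $e_j$ be the alternating sum of the multiplicities of $\E(-j)$ in the
groups $H^a(Y,\E)$, and put $e(t)=\sum e_jt^j$. For $p\ne\ell$ apply
Theorem~\ref{main}(iii) over the Witt vectors of $\overline\F_p$. The
specialisation isomorphism commutes with the decomposition group at $p$.
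By the trace formula and \ref{facts}(a), the variety
$\PP(V_\Z\otimes\F_q)\git\mathfrak G_{\F_q}$ has $e(q)$ rational points
for every power $q$ of $p$. It follows that $e(t)$ does not depend on
$\ell$, so the formula holds for all $p$.

Each of these points corresponds to a Frobenius-stable orbit of $\Gm$ on
the affine quotient with its vertex removed. By Lang's theorem such an
orbit has $q-1$ rational points. So we may take $m_{V'}(t)=1+(t-1)e(t)$.

(iii) The graded ring $\Q[V]^G$ is regular, so it is a polynomial ring.
Hence the fibres of $V_\Z\git\mathfrak G$ are affine $d$-spaces for
almost all $p$, and (ii) forces $m_{V'}(t)=t^d$. The last assertion is
clear if $p=0$. If $p>0$, work over the Witt vectors of $\k$. The
dualising complex of the generic fibre is $\F_\ell[2d]$. We have
$R\Psi\F_\ell=\F_\ell$ by Theorem~\ref{main}(i), and $R\Psi$ commutes
with duality. So the special fibre also has dualising complex
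$\F_\ell[2d]$.
\end{proof}

\end{document}
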